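\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[fourth order cubic nonlinear Schr\"odinger equation]
{The well-posedness threshold for the fourth order cubic nonlinear Schr\"odinger equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized fourth order cubic nonlinear Schr\"odinger equation
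\[
i\partial_tu+\partial_x^4u=\pm\Big(|u|^2-2\int_\T|u|^2\Big)u,\qquad (t,x)\in\R\times\T .
\]
It was known to be well-posed in $H^s$ for $s\ge-\frac13$ and ill-posed for $s<-\frac76$. We show that for both signs the threshold is $s=-\frac23$. For $s>-\frac23$ the equation is globally well-posed. This range includes white noise. For $s<-\frac23$ there is an arbitrarily small datum with uncountably many solutions, each of which is a strong limit of smooth solutions. The main tool is an approximate zero curvature representation of this non-integrable equation. It yields action-angle coordinates up to an error of the size of the resonant six-wave interactions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{align}\label{4NLS}\tag{4NLS}
\begin{cases}
i\partial_tu+\partial_x^4u=\mu\big(|u|^2-2\int_\T|u|^2\big)u,\quad (t,x)\in\R\times\T,\\
u(0)=u_0\in H^s(\T).
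\end{cases}
\end{align}
The circle $\T=\R/2\pi\mathbb Z$ is given total measure one. The sign $\mu=1$ is focusing and $\mu=-1$ is defocusing. The flow conserves the mass $\int|u|^2$ and the Hamiltonian
\[
H=H_0+Q,\qquad H_0=\int|\partial_x^2u|^2,\qquad Q=-\frac\mu2\int|u|^4+\mu\Big(\int|u|^2\Big)^2,
\]
and smooth data give global smooth solutions. For $L^2$ data a phase factor removes the mass term and leaves the usual biharmonic NLS, whose scaling critical space is $\dot H^{-3/2}$. Below $L^2$ the mass term is needed for solutions to exist \cite{OW}.

The basic question is how far well-posedness persists once the solution map stops being uniformly continuous. For the integrable cubic NLS on the line it persists for all $s$ above scaling \cite{HKV}. For the fourth order equation on the line, Seong proved well-posedness for $s\ge-\frac12$ \cite{S1}. Following Koch--Tataru \cite{KT}, he then obtained a priori bounds and weak solutions for $s>-\frac34$ \cite{S2}. What is missing there is an estimate for the difference of two solutions. See \cite{IMT} for recent a priori bounds for other non-integrable cubic flows.

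The same obstacle appears on the circle. Oh--Wang \cite{OW} constructed global solutions of \eqref{4NLS} for $s>-\frac9{20}$ and proved well-posedness for $s>-\frac13$. The case $s=-\frac13$ is treated by Kwak \cite{Kwak} and Brun--Li--Liu--Zine \cite{BLLZ}. Choffrut--Pocovnicu \cite{CP} proved norm inflation for $s<-\frac76$. The gap $-\frac76\le s<-\frac13$ is pointed out in \cite{BLLZ}. Our main results close it, except for one point.

\begin{theorem}[Global well-posedness]\label{thm:wp}
Let $\mu=\pm1$ and $-\frac23<s\le0$. For every $T>0$, the solution map of \eqref{4NLS}, defined on $C^\infty(\T)$, extends uniquely to a continuous map
\[
H^s(\T)\to C([-T,T];H^s(\T)).
\]
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{thm:ip}
Let $\mu=\pm1$, $s_0<-\frac23$ and $\delta>0$. There are $u_0\in\bigcap_{s<-2/3}H^s(\T)$ with $\|u_0\|_{H^{s_0}}<\delta$ and functions $u^\varepsilon$, $0\le\varepsilon\le1$, with $u^\varepsilon(0)=u_0$ and the following properties.
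\begin{enumerate}[(i)]
\item Each $u^\varepsilon$ is the limit of a sequence of smooth solutions of \eqref{4NLS}, in $C([0,1];H^s)$ for every $s<-\frac23$.
\item No two of the $u^\varepsilon$ agree on any interval $[0,T]$ with $T>0$.
\end{enumerate}
In particular, for $s<-\frac23$ the solution map has no continuous extension to any neighborhood of $0$ in $H^s$, on any time interval.
\end{theorem}

\begin{remark}
White noise belongs almost surely to $H^s$ for all $s<-\frac12$. Oh--Tzvetkov--Wang \cite{OTW} solved \eqref{4NLS} for such data by probabilistic methods. Theorem \ref{thm:wp} gives a deterministic continuous flow at this regularity. We do not treat the endpoint $s=-\frac23$, and we make no claim about the equation on the line.
\end{remark}

We now describe the proof. The Fourier coefficient $u_n$ rotates with frequency about $n^4+\mu|u_n|^2$. To compare two solutions one must therefore know $|u_n(t)|^2$ up to a bounded error, although it may be as large as $|n|^{-2s}$. This point of view goes back to Takaoka--Tsutsumi \cite{TT}. One integration by parts in time achieves it for $s\ge-\frac13$, and further steps meet resonances.

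Near a high frequency, however, the equation is close to the integrable cubic NLS. We use this to construct coordinates $z_n$ in which, schematically,
\[
\dot z_n=i\big(n^4+\mu|z_n|^2+\text{real corrections}\big)z_n+O\big(|n|^{-4}|u|^5\big).
\]
First, we decouple the frequency scales by canonical transformations, starting from infinite frequency. Second, for each $n$ we construct a connection, depending locally on the solution, whose curvature is of fifth order. The coordinate $z_n$ is read off from its Floquet form. Finally, the quintic error is controlled by the $L^6$ estimate of Bourgain--Demeter \cite{BD}.

Several ideas are borrowed. The connection is a deformation of the one of Zakharov--Shabat \cite{ZS}, and the $z_n$ imitate the Birkhoff coordinates of NLS \cite{GK}. That perturbations of integrable equations can remain integrable to higher order is due to Kodama \cite{Ko}. The role of resonant amplitudes as the obstruction is due to Zakharov--Schulman \cite{ZSc}. We use the division lemma of Ifrim--Tataru \cite{IT}. Normal forms are combined with Strichartz estimates on $\T$ in \cite{BGR}.

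Theorem \ref{thm:ip} uses the same coordinates. An infinite chain of six-wave resonances behaves like a chain of coupled pendula. It is so stiff that a detuning at its far end is felt at the near end, whatever its length. Finite chains of resonances were used for norm growth in \cite{CKSTT}, and lacunary data for non-uniqueness in \cite{CoP}. Non-unique generalized solutions of the periodic NLS were constructed in \cite{Ch,Pe} by other methods. Our solutions are strong limits of exact smooth solutions.

\textbf{Organization of paper.} Section \ref{sec:spaces} contains the function spaces and basic estimates. The frequency scales are decoupled in Section \ref{sec:dec}, and global a priori bounds are proved in Section \ref{sec:apriori}. The coordinates $z_n$ are constructed in Section \ref{sec:actions}. Theorems \ref{thm:wp} and \ref{thm:ip} are proved in Sections \ref{sec:wp} and \ref{sec:ip}.

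\begin{remark}
Here is a heuristic explanation of the exponent. Take six resonant modes of frequency $N$ and amplitude $N^{-s}$. Their interaction coefficient has size $N^{-4}$. The exchanged action $p$ and the relative phase $\phi$ then satisfy
\[
\dot p\approx -N^{-4-6s}\sin\phi,\qquad \dot\phi\approx p .
\]
This is a pendulum of frequency $N^{-2-3s}$, which is unbounded exactly when $s<-\frac23$.
\end{remark}

\textbf{Notation.} We write $u=\sum u_ne^{inx}$, $D=-i\partial_x$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\T)}$. Fix an even smooth function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. For dyadic $N$ let $P_{\le N}=\chi(D/N)$, and let $P_N$ be the corresponding Littlewood--Paley pieces. We write $u_{\lesssim K}=P_{\le CK}u$ with a large absolute constant $C$. Similarly, $u_{\sim n}$ is a smooth projection that keeps the modes $m$ with $1/C\le m/n\le C$. In an estimate for the $n$-th mode, $N$ means $1+|n|$. Divided differences are denoted by $\omega[\xi,\eta]$ and $\omega[\xi,\eta,\ell]$.

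The Hamiltonian vector field of $G$ is $(\cX_G)_n=i\,\partial G/\partial\bar u_n$, and $\{F,G\}=dF[\cX_G]$. A function of $u$ is \emph{invariant} if it is unchanged by $u\mapsto e^{i\alpha}u(\cdot+y)$. A function with index $n$ is \emph{covariant} if it transforms like $u_n$.

We call a function \emph{holomorphic} if it is holomorphic in $(u,\bar u)$, regarded as independent variables. Its bounds are always meant on complex balls, so that Cauchy's estimates apply. We call it real if it takes real values when the second variable is the conjugate of the first.

\section{Function spaces and basic estimates}\label{sec:spaces}

Throughout, $0.66\le r\le0.67$ and $K_0$ is a large dyadic number. We take $r<\frac23$ for Theorem \ref{thm:wp} and $r=0.67$ for Theorem \ref{thm:ip}. Define
\begin{gather*}
\|f\|_X=\sup_{K\ge K_0}K^{-r}\|P_{\le K}f\|_2,\qquad
\|f\|_B=\sum_NN^{-r}\|P_Nf\|_6,\\
\|f\|_{(K)}=\sum_{L\le CK}L^{-1/2}\|P_Lf\|_6 .
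\end{gather*}
By H\"older's and Bernstein's inequalities,
\[
\|f\|_X\le\|f\|_B,\qquad \|f\|_{(K)}\lesssim K^{r-\frac12}\|f\|_B,\qquad \|f\|_B+\|f\|_{(K)}\lesssim\|f\|_{H^{-1/20}} .
\]
Suppose $G$ is holomorphic on $\{z\in B:\|z\|_X<2\}$ with $|G|\le(1+\|z\|_B)^5$. Then Cauchy's estimate gives, for $\|z\|_X,\|z'\|_X\le1$,
\begin{equation}\label{cauchy}
|G(z)-G(z')|\lesssim(1+\|z\|_B+\|z'\|_B)^5\|z-z'\|_B .
\end{equation}

\begin{lemma}[Strichartz estimate]\label{lem:str}
Let $J$ be an interval with $|J|\le1$, let $t_0\in J$ and $\epsilon>0$. Then
\begin{multline*}
\|P_Ny\|_{L^6(J\times\T)}\lesssim N^\epsilon\min\big(|J|^{\frac16}+N^{-\frac13},|J|^{\frac1{12}}\big)\\
\times\big(\|P_Ny(t_0)\|_2+\|(\partial_t-i\partial_x^4)P_Ny\|_{L^1(J;L^2)}\big).
\end{multline*}
\end{lemma}

\begin{proof}
By Duhamel's formula it suffices to consider free waves. We use \cite[Theorem 2.2]{BD}: if the points $\xi$ are $R^{-1/2}$-separated on a compact $C^2$ plane curve of nonvanishing curvature, then the mean of $|\sum a_\xi e^{i\xi\cdot y}|^6$ over a disc of radius $R$ is $O(R^\epsilon\|a\|_{\ell^2}^6)$. Take $\xi=(n/N,n^4/N^4)$, $y=(Nx,N^4t)$ and $R\approx N^2$. This gives the constant $N^{\epsilon-1/3}$ for $|J|\le N^{-2}$, and summing over subintervals gives the first bound. The second follows from the first if $N\ge|J|^{-1/4}$, and from Bernstein's inequality otherwise.
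\end{proof}

A \emph{symbol of size $\alpha$ at scales $K_1,\dots,K_k$} is a function $\alpha g(\xi_1/K_1,\dots,\xi_k/K_k)$, with $g$ in a bounded subset of $C_c^\infty$. The associated multilinear operator is an integral of products of translates against a kernel of mass $O(\alpha)$. It therefore obeys H\"older's inequality with constant $O(\alpha)$, and its $j$-th argument may be restricted to frequencies $\lesssim K_j$. This remains true if we remove the mean of a partial product, or apply to it the multiplier $1_{k\ne0}/k$, which maps $L^1$ to $L^\infty$.

For $\xi\in\R^4$ put $\Sigma=\xi_1-\xi_2+\xi_3-\xi_4$ and $\Omega=\xi_1^4-\xi_2^4+\xi_3^4-\xi_4^4$. On $\Gamma=\{\Sigma=0\}$ we have
\begin{equation}\label{factor}
\Omega=(\xi_1-\xi_2)(\xi_2-\xi_3)\big(|\xi|^2+2(\xi_1+\xi_3)^2\big).
\end{equation}
Thus $\Sigma=\Omega=0$ exactly on the \emph{resonant set} $\{\xi_1,\xi_3\}=\{\xi_2,\xi_4\}$. We write $\sum\pm$ for alternating sums.

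\begin{lemma}[Division lemma, cf.\ \cite{IT}]\label{lem:div}
Let $g\in C_c^\infty(\R^4\setminus\{0\})$ vanish on the resonant set. Then $g/\Omega$ is smooth on $\Gamma$. Moreover $g=\Sigma g_1+\Omega g_2$, with $g_1,g_2$ smooth and supported in any given neighborhood of $\operatorname{supp}g$. They can be taken real if $g$ is real.
\end{lemma}

\begin{proof}
On $\Gamma$, the function $g$ vanishes on the transversal planes $\xi_1=\xi_2$ and $\xi_2=\xi_3$. So the first claim follows from \eqref{factor}. Let $g_2$ be a smooth extension of $g/\Omega$, and put $g_1=(g-\Omega g_2)/\Sigma$.
\end{proof}

We also record a consequence of the Cauchy--Schwarz inequality in $(k,l)$:
\begin{equation}\label{cubic}
\Big\|\sum_{k,l\ne0}\frac{|a_{n-k}b_{n-k-l}c_{n-l}|}{|k||l|}\Big\|_{\ell^2_n}\lesssim\|a\|_{\ell^2}\|b\|_{\ell^2}\|c\|_{\ell^2}.
\end{equation}

\section{Decoupling of the frequency scales}\label{sec:dec}

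Fix a real, even, symmetric function $c_*\in C^\infty(\R^4\setminus\{0\})$, homogeneous of degree $0$. We require that it equals $1$ near the diagonal and is supported where all $\xi_i/\xi_j\in[\frac12,2]$. Set $c_K=c_*+(1-c_*)\prod_j\chi(\xi_j/K)$ and $H_K=H_0+Q_K$, where
\[
Q_K=-\frac\mu2\sum_{\Gamma\cap\mathbb Z^4}c_K\,u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}+\mu\sum_{m,n}c_K(m,m,n,n)|u_m|^2|u_n|^2 .
\]
Thus $H_\infty=H$, and above frequency $K$ the Hamiltonian $H_K$ couples only comparable frequencies. Its nonlinearity is
\begin{equation}\label{field}
(\cX_{Q_K})_n=-i\mu\sum_{n_1-n_2+n_3=n}c_K\,u_{n_1}\bar u_{n_2}u_{n_3}+i\sigma(n)u_n,
\end{equation}
where $\sigma(\xi)=2\mu\sum_mc_K(m,m,\xi,\xi)|u_m|^2$. We call the two terms the local part and the mean field part. Put
\[
S_K(u)=K^r+\|u_{\lesssim K}\|_6 .
\]

\begin{lemma}\label{lem:step}
For large dyadic $K$ there is a symplectic map $\Phi_K$ that involves only the modes $|n|\lesssim K$ and commutes with translations and phase rotations. The maps $\Phi_K^{\pm1}$ are holomorphic for $\|u_{\lesssim K}\|_2\lesssim K^r$, and there
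\begin{equation}\label{step}
\|\Phi_K^{\pm1}u-u\|_2\lesssim K^{-3}\|u_{\lesssim K}\|_2^3,\qquad H_K\circ\Phi_K=H_{K/2}+\cP_K+\cE_K .
\end{equation}
Here $\cP_K$ is sextic, $\cE_K$ vanishes to order eight, and
\begin{align}
|\cP_K(f_1,\dots,f_6)|&\lesssim\min\Big(K^{-\frac{15}4}\prod\|(f_j)_{\lesssim K}\|_6,\ K^{-1}\prod\|f_j\|_{(K)}\Big),\label{PK}\\
|d\cE_K(u)[w]|&\lesssim K^{-4.3}S_K(u)^5\|w_{\lesssim K}\|_6 .\label{EK}
\end{align}
\end{lemma}

\begin{proof}
All modes that occur are $\lesssim K$, and we drop this subscript.

\textbf{Step 1.} The symbol $c_K-c_{K/2}$ is supported in $|\xi|\approx K$, away from the diagonal. Define the real quartic form $F_4$, without resonant terms, by
\[
\{F_4,H_0\}=Q':=Q_K-Q_{K/2}.
\]
By the symmetry $\xi_1\leftrightarrow\xi_3$ we may restrict it smoothly to $|\xi_1-\xi_2|\le2|\xi_2-\xi_3|$. By \eqref{factor} its symbol is then $f(\xi)/(K^3k)$, where $k=\xi_1-\xi_2\ne0$ and $f$ has size $1$ at scale $K$. In particular $|F_4|\lesssim K^{-3}\|u\|_2^4$. At $k=0$,
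\[
\varphi(\xi,\eta):=f(\xi,\xi,\eta,\eta)=\text{const}\cdot K^3\,\frac{(c_K-c_{K/2})(\xi,\xi,\eta,\eta)}{\xi^3-\eta^3}.
\]
For $|\eta|\le K/8$ the numerator does not depend on $\eta$. In that region $\varphi$ is therefore a smooth function of $\xi/K$ and $(\eta/K)^3$.

\textbf{Step 2.} Let $\tilde Q=\frac12(Q_K+Q_{K/2})$, with symbol $\tilde c$. We claim that
\begin{equation}\label{six}
\{\tilde Q,F_4\}=\{F_6,H_0\}+\cP_K,\qquad |F_6|\lesssim K^{-6}\log K\,\|u\|_2^6 .
\end{equation}
Call a sextic form \emph{of type $L$} if it is bounded by $K^{-3}L^{-1}\prod\|f_j\|_6$ and three of its arguments have frequency $\lesssim L$. A sum of such forms over dyadic $L$ with $K^{3/4}\lesssim L\lesssim K$ satisfies \eqref{PK}. Indeed, $\|f_{\lesssim L}\|_6\lesssim L^{1/2}\|f\|_{(K)}$.

We compute $dF_4[\cX_{\tilde Q}]$. The mean field part multiplies the symbol of $F_4$ by $i\sum\pm\sigma(\xi_j)$. This factor vanishes at $k=0$, so the result is of type $K$.

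The local part acts either on the pair $(\xi_1,\xi_2)$ or on the pair $(\xi_3,\xi_4)$. The two cases are alike, and we take the second. That pair is replaced by four frequencies $\eta_j$ with $\eta_4=\eta_1-\eta_2+\eta_3+k$. After symmetrizing in $\eta_1\leftrightarrow\eta_3$ and in $\eta_2\leftrightarrow\eta_4$, the symbol is $g/(K^3k)$ with $g$ of size $1$ at scale $K$. Its restriction to $k=0$ is
\[
g_0(\xi_1,\eta_1,\eta_2,\eta_3)=\text{const}\cdot\tilde c(\eta')\sum\pm\varphi(\xi_1,\eta'_j),
\]
where $\eta'=(\eta_1,\eta_2,\eta_3,\eta_1-\eta_2+\eta_3)$. We keep a cutoff to $|k|\lesssim K$ implicit. The difference $g-g_0$ is divisible by $k$ and gives a form of type $K$.

Decompose $g_0=\sum g_L$ smoothly according to $|\eta'|\approx L$, the lowest piece covering $|\eta'|\lesssim K^{3/4}$. By Step 1, $g_L$ has size $(L/K)^3$, at scale $K$ in $\xi_1$ and scale $L$ in $\eta'$. The lowest piece gives a form of type $K^{3/4}$. The other pieces vanish on the resonant set. By Lemma \ref{lem:div}, $g_L=\Omega(\eta')h_L$ with $h_L$ of size $K^{-3}L^{-1}$.

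The full resonance function is $\Omega_6=\xi_1^4-\xi_2^4+\Omega(\eta)=\Omega(\eta')+k\pi$, where $\pi$ is a cubic polynomial in the frequencies. Thus
\[
\frac{g_L}{K^3k}=\Omega_6\frac{h_L}{K^3k}-\frac{\pi}{K^3}h_L .
\]
The last term is of type $L$. The first is a bracket with $H_0$ and defines the contribution to $F_6$. We bound that contribution by $K^{-6}\|u\|_2^6$, placing two factors of frequency $\lesssim L$ in $L^\infty$. Taking real parts, we obtain \eqref{six}.

\textbf{Step 3.} Let $\Phi^\tau$ be the flow of $F_4+F_6$, and $\Phi_K=\Phi^1$. The bounds on $F_4$ and $F_6$ give the first part of \eqref{step}. For $|\tau|\le1$ they also give
\[
\|\Phi^\tau u-u-\tau\cX_{F_4}\|_2\lesssim K^{5r-6}\log K .
\]
Since $H_0\circ\Phi^1-H_0=\int_0^1\{H_0,F_4+F_6\}\circ\Phi^\tau d\tau$, the second part of \eqref{step} holds with
\begin{align*}
\cE_K={}&Q_K\circ\Phi^1-Q_K-\{Q_K,F_4\}-\int_0^1\big(Q'\circ\Phi^\tau-Q'-\tau\{Q',F_4\}\big)d\tau\\
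&-\int_0^1\big(G\circ\Phi^\tau-G\big)d\tau,\qquad\qquad G=d\tilde Q[\cX_{F_4}]-\cP_K .
\end{align*}
For $h=\Phi^\tau u-u$ and for $h=\cX_{F_4}$, Bernstein's inequality gives $\|h\|_3\lesssim K^{3r-17/6}$ and $\|h\|_6\lesssim K^{3r-8/3}$. Taylor's formula and H\"older's inequality now yield
\[
|\cE_K|\lesssim K^{6r-\frac{17}3}S_K^2+K^{5r-6}(\log K)S_K^3+K^{3r-\frac83-\frac{15}4}S_K^5\lesssim K^{3r-\frac{17}3}S_K^5 .
\]
Apply Cauchy's estimate with radius $K^r/\|w\|_6$. Since $2r-\frac{17}3<-4.3$, this gives \eqref{EK}.
\end{proof}

From now on $\cN=\cX_{Q_{K_0}}$, and sums over $K$ run over dyadic $K>K_0$.

\begin{prop}\label{prop:dec}
For large $K_0$ there is a holomorphic map $u\mapsto v$ on $\{\|u\|_X<4\}$, with $\|v-u\|_{H^{1/2}}\lesssim1$, that takes smooth solutions of \eqref{4NLS} in this ball to solutions of
\begin{equation}\label{veq}
\partial_tv=i\partial_x^4v+\cN(v)+R .
\end{equation}
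The remainder $R$ is a holomorphic function of $u\in B$. Its lowest order term is $\sum_K\cX_{\cP_K}$, and
\begin{align}
\|P_{\ge N}R\|_2&\lesssim\sum_{K\gtrsim N}K^{-\frac{41}{12}}S_K(v)^5,\label{R1}\\
\Big|R_n-\sum_K\cX_{\cP_K}(v)_n\Big|&\lesssim N^{-0.8}(1+\|v\|_B)^5.\label{R2}
\end{align}
The constants do not depend on $K_0$.
\end{prop}

\begin{proof}
Start with $u^{(K_1)}=u$ for a large $K_1$, put $u^{(K/2)}=\Phi_K^{-1}u^{(K)}$, and let $v=u^{(K_0)}$. By \eqref{step}, the step at scale $K$ moves its argument by $O(K^{3r-3})$ in $L^2$. Its differential is $\mathrm{Id}+O(K^{2r-3})$ on $L^2$. Hence the compositions and their differentials converge as $K_1\to\infty$, and all $u^{(K)}-u$ are bounded in $H^{1/2}$.

A smooth solution solves the equation of $H_{K_1}$ up to an error that tends to zero in $L^2$. So \eqref{veq} holds with
\[
R=\sum_K\mathcal J_K\,\cX_{\cP_K+\cE_K}(u^{(K/2)}),
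\]
where $\mathcal J_K$ is the differential of $u^{(K/2)}\mapsto v$. The $K$-th term has frequencies $\lesssim K$. By \eqref{PK}, \eqref{EK} and Bernstein's inequality, its $L^2$ norm is $O(K^{\frac13-\frac{15}4}S_K^5)$. This proves \eqref{R1}. The sum converges for $v\in B$ because $5r-\frac{41}{12}<-0.06$.

For \eqref{R2} we omit the factor $(1+\|v\|_B)^5$. Only scales $\gtrsim N$ affect the $n$-th mode, so replacing $\mathcal J_K$ by the identity costs $N^{2r-3}$. The terms $\cE_K$ contribute $N^{5r-4.3}$. Finally, $\|e^{inx}\|_{(K)}\lesssim N^{-1/2}$ and $\|u^{(K/2)}-v\|_{(K)}\lesssim1$. Replacing $u^{(K/2)}$ by $v$ therefore costs
\begin{equation}\label{replace}
N^{-\frac12}\sum_{K\gtrsim N}K^{-1+4(r-\frac12)}\lesssim N^{-0.82}.
\end{equation}
This completes the proof.
\end{proof}

\section{A priori estimate}\label{sec:apriori}

Given $-\frac23<s\le0$, choose $\rho$ and $r$ such that
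\begin{equation}\label{exps}
\max(0.66,-s)<\rho<r<\tfrac23,\qquad 3r-\tfrac43<\rho .
\end{equation}

\begin{prop}\label{prop:apriori}
Let $A,T\ge1$, and let $K_0$ be large depending on $A,T$. Then every smooth solution with $\|u_0\|_{H^s}\le A$ satisfies
\[
\|v\|_{L^\infty([0,T];X)}\le K_0^{\rho-r},\qquad \|P_Nv\|_{L^6([0,T]\times\T)}\le N^{\frac{\rho+r}2}\quad(N>K_0).
\]
\end{prop}

\begin{proof}
Assume that on $[0,T']\subset[0,T]$ we have
\begin{align}
\|P_{\le N}v\|_{L^\infty L^2}&\le N^\rho&&(N\ge K_0),\label{B1}\\
\|P_{\le N}v\|_{L^6(J\times\T)}&\le N^{r-\frac4{27}}&&(N\ge K_0,\ |J|\le N^{-\frac{16}9}),\label{B2}\\
\|P_Nv\|_{L^6_{t,x}}&\le N^{\frac{\rho+r}2}&&(N>K_0).\label{B3}
\end{align}
By \eqref{B1}, $u$ lies well inside the domain of Proposition \ref{prop:dec}. Since $v\in C_tH^{1/2}$, only finitely many of these inequalities are in question. By continuity it is enough to improve each by a factor $2$. Constants below may depend on $A,T$, but not on $K_0$.

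Summing \eqref{B2} with $N=K_0$ over intervals, and using \eqref{B3}, gives $\|S_K\|_{L^6_t}\lesssim K^r+K_0^{22/27}$. Hence, by \eqref{R1},
\begin{equation}\label{Rsmall}
\|R\|_{L^1L^2}\lesssim K_0^{\frac{110}{27}-\frac{41}{12}}=K_0^{\frac{71}{108}},\qquad \tfrac{71}{108}<0.66<\rho .
\end{equation}
Decomposing $c_{K_0}$ dyadically, we also have $\|P_{\le N}\cN(v)\|_2\lesssim\log N\,\|v_{\lesssim N}\|_6^3$ for $N\ge K_0$. On an interval $J$ as in \eqref{B2}, this gives
\[
\|P_{\le N}\cN(v)\|_{L^1(J;L^2)}\lesssim N^{-\frac89+3r-\frac49}\log N\lesssim N^\rho .
\]
Lemma \ref{lem:str} now shows that
\[
\|P_{\le N}v\|_{L^6(J\times\T)}\lesssim N^{\rho+\epsilon-\frac4{27}},\qquad \|P_Nv\|_{L^6(J\times\T)}\lesssim N^{\rho+\epsilon-\frac8{27}}.
\]
The first bound improves \eqref{B2}. The second, summed over $O(N^{16/9})$ intervals, improves \eqref{B3}.

For \eqref{B1}, let $M_N=\sum\chi(n/N)|v_n|^2$. The symbol of $\{M_N,Q_{K_0}\}$ is a multiple of $c_{K_0}\sum\pm\chi(\xi_j/N)$. It has size $1$ at scale $N$, and it vanishes near the origin and on the resonant set. By Lemma \ref{lem:div} there is a quartic form $M_N'$, with symbol of size $N^{-4}$, such that $\{M_N',H_0\}=-\{M_N,Q_{K_0}\}$. Then $|M_N'|\lesssim N^{4\rho-3}$ and
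\[
\Big|\frac d{dt}(M_N+M_N')\Big|\lesssim N^{-4}\log N\,\|v_{\lesssim N}\|_6^6+N^\rho\|R\|_2 .
\]
Since $6\cdot\frac{22}{27}<5$, we obtain from \eqref{Rsmall} that
\[
M_N(t)\lesssim N^{-2s}+N+N^{\rho+\frac{71}{108}}\ll N^{2\rho}.
\]
This improves \eqref{B1}.
\end{proof}

\section{Almost conservation of the actions}\label{sec:actions}

Let $N_0=CK_0$ with $C$ large, and fix $n\ge N_0$. Until Proposition \ref{prop:nf} only frequencies comparable to $n$ occur. There $c_{K_0}=c_*$, and we write $v$ for $v_{\sim n}$ inside norms. We work on the complex ball $\|v\|_2<\epsilon_0N$, with $\epsilon_0$ small. On this ball $\|v\|_\infty\lesssim N^{3/2}$.

Put $\omega(\xi)=\xi^4-n^4-4n^3(\xi-n)$. In the next three lemmas, $\partial_t$ denotes differentiation along the vector field $i\omega(D)v+\cN(v)$.

Let $\mathfrak g=\R\oplus\mathbb C$ be the Lie algebra with bracket and invariant form
\[
[(b,q),(a,p)]=\big(\mu\operatorname{Im}(\bar qp),\,i(bp-aq)\big),\qquad\langle(b,q),(a,p)\rangle=ba+\mu\operatorname{Re}(\bar qp).
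\]
For $U=(b,q)$ and $V=(a,p)$, the curvature $\mathcal F=\partial_tU-\partial_xV+[U,V]$ is
\begin{equation}\label{curv}
\mathcal F=\big(b_t-a_x+\mu\operatorname{Im}(\bar qp),\ q_t-p_x+i(bp-aq)\big).
\end{equation}

\begin{lemma}[Approximate zero curvature]\label{lem:curv}
There are $\mathfrak g$-valued functions $U(\lambda)$, $V(\lambda)$ on $\T$, polynomial in $v,\bar v$ and $\lambda$, such that for $|\lambda|\le1$
\begin{gather*}
\|U-(\lambda,0)\|_2\lesssim N^{-1}\|v\|_2,\qquad \|dU[w]\|_1\lesssim N^{-1}\|w\|_1,\qquad \|V\|_{H^{-1}}\lesssim N^2,\\
\mathcal F=\mathcal F_1+\lambda^5\mathcal F_2,\qquad \|\mathcal F_1\|_1\lesssim N^{-5}\|v\|_5^5,\qquad \|\mathcal F_2\|_1\lesssim1,
\end{gather*}
with $\mathcal F_1,\mathcal F_2$ polynomial. The part of $U(0)$ linear in $v$ has mean $(0,v_n/(\sqrt3n))$, and $V(0)=0$ when $v=0$. The substitution $v\mapsto e^{i\alpha}v(\cdot+y)$ translates $U,V$ by $y$ and multiplies their second components by $e^{i(\alpha+ny)}$.
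\end{lemma}

\begin{proof}
Let $\ell$ be a real parameter with $\ell/n$ close to $1$. We look for
\[
b=\ell+b_2+b_4,\qquad a=\omega(\ell)+a_2+a_4,\qquad q=q_1+q_3,\qquad p=p_1+p_3,
\]
where the index is the degree in $v$, such that \eqref{curv} vanishes through degree four. At first we omit the mean field part of $\cN$.

\textbf{Degree 1.} Let $\beta$ be a real cutoff at scale $n$, supported in $[n/2,2n]$ and equal to $1$ on the range of $\ell$. Put $\kappa=1/(\sqrt3\ell)$ and
\begin{equation}\label{p1}
q_1=\kappa\beta(D)v,\qquad p_1=\kappa\beta(D)\,\omega[D,\ell]v .
\end{equation}

\textbf{Degree 2.} Let $b_2$ have a real symmetric symbol, to be chosen. The quadratic terms cancel if
\begin{equation}\label{a2}
a_2(\xi,\eta)=\omega[\xi,\eta]\,b_2(\xi,\eta)-\tfrac12\mu\kappa^2\beta(\xi)\beta(\eta)\,\omega[\xi,\eta,\ell].
\end{equation}

\textbf{Degree 3.} With $\xi_4=\ell$, we must solve
\begin{equation}\label{deg3}
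(\Omega-4n^3\Sigma)q_3-\Sigma p_3+\kappa g=0,
\end{equation}
where $g$ is the symmetrization in $\xi_1\leftrightarrow\xi_3$ of
\[
-\mu\beta(\xi)c_*(\xi_1,\xi_2,\xi_3,\xi)+\beta(\xi_3)\big(b_2(\xi_1,\xi_2)\,\omega[\xi_3,\ell]-a_2(\xi_1,\xi_2)\big),
\]
and $\xi=\xi_1-\xi_2+\xi_3$. Use \eqref{a2} and the identity $\omega[\eta,\eta,\ell]+\omega[\eta,\ell,\ell]=\omega'[\eta,\ell]$. At the resonant point $(\eta,\eta,\ell,\ell)$ we find
\[
2g=-2\mu c_*(\eta,\eta,\ell,\ell)+\tfrac12\mu\kappa^2\beta(\eta)^2\omega'[\eta,\ell]+b_2(\eta,\eta)\big(\omega'(\ell)-\omega'(\eta)\big).
\]
The first two terms cancel at $\eta=\ell$, because $\kappa^2\omega''(\ell)=4$. Hence the equation $g=0$ defines a smooth function $b_2(\eta,\eta)$ with compact support in $\eta>0$. We extend it to a real symmetric symbol with compact support in $(0,\infty)^2$. Now $g$ vanishes on the resonant set, and Lemma \ref{lem:div} solves \eqref{deg3} with real symbols $q_3,p_3$.

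\textbf{Degree 4.} We must cancel $\mu\operatorname{Im}(\bar q_1p_3+\bar q_3p_1)$ plus the quartic part of $\partial_tb_2$. This density has a purely imaginary symbol. It is also real valued, so its symmetrized symbol is real on the resonant set. The symbol therefore vanishes there. Lemma \ref{lem:div} provides $b_4,a_4$, and we take their real parts.

\textbf{Mean field.} By \eqref{field}, this part replaces $\omega$ by $\omega+\sigma$, where $\sigma$ is quadratic in $v$ and independent of $x$. We make the same replacement in $\omega(\ell)$, \eqref{p1} and \eqref{a2}, and leave $U$ unchanged. The identities of degrees one and two are linear in $\omega$. So the terms of degree at most four still cancel.

\textbf{Bounds.} The construction is homogeneous in $(\xi,\ell,n)$. The terms of degree $j$ in $U$, $V$ and $\mathcal F$ thus have symbols at scale $N$ of sizes $N^{1-2j}$, $N^{4-2j}$ and $N^{5-2j}$. Each $\ell$-derivative gains a factor $N^{-1}$. Since $j\ge5$ in $\mathcal F$, we get $\|\partial_\ell^k\mathcal F\|_1\lesssim N^{-5-k}\|v\|_5^5$.

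Replace $U,V$ by their Taylor polynomials of degree four in $\lambda=\ell-n$. The new curvature is the Taylor polynomial $\mathcal F_1$ of the old one, plus terms $\lambda^kO(N^{5-k})$ with $5\le k\le8$. Finally replace $(b,q,a,p)$ by $(b-n,e^{-inx}q,a,e^{-inx}p)$. This multiplies the second component of $\mathcal F$ by $e^{-inx}$.

The bounds for $U$ follow from H\"older's inequality. The terms of $V$ of degree $j\ne1$ are $O(N^2)$ in $L^1$. The symbol of $p_1$ is $O(N(1+|\xi-n|))$, so $\|e^{-inx}p_1\|_{H^{-1}}\lesssim N\|v\|_2\lesssim N^2$. The remaining claims are clear from the construction.
\end{proof}

\begin{lemma}[Floquet form]\label{lem:floquet}
There is an analytic map $\cY$ from a neighborhood of $0$ in $L^2(\T;\mathfrak g)$ to $\mathfrak g$ with the following properties. It is translation invariant and commutes with automorphisms of $\mathfrak g$. If $U$ is constant, then $\cY(U)=U$ and $d\cY(U)[F]=\int F$. In general, for smooth $V$,
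\[
|d\cY(U)[F]|\lesssim\|F\|_1,\qquad d\cY(U)\big[V_x-[U,V]\big]=[W,\cY(U)].
\]
Here $W\in\mathfrak g$ is analytic in $U$ and linear in $V$, with $|W|\lesssim\|V\|_{H^{-1}}$.
\end{lemma}

\begin{proof}
Realize $\mathfrak g$ by matrices. For $\Xi$ of mean zero and $Y$ constant, put $g=e^\Xi$ and $U=gYg^{-1}+g_xg^{-1}$. The differential at $0$ is $(\Xi,Y)\mapsto\Xi_x+Y$. So this map has a local analytic inverse, both from $L^2$ to $H^1\times\mathfrak g$ and from $L^1$ to $W^{1,1}\times\mathfrak g$. Define $\cY(U)=Y$. The symmetries follow from uniqueness, and the first bound from the $L^1$ statement.

With $\nabla=\partial_x-[U,\cdot]$ we have, for constant $W$,
\[
\delta U=g\,\delta Yg^{-1}+\nabla(\delta g\,g^{-1}),\qquad \nabla(gWg^{-1})=g[W,Y]g^{-1}.
\]
Also $\delta g\,g^{-1}=E\,\delta\Xi$, where $E=(e^{\ad\Xi}-1)/\ad\Xi$ is close to the identity in $H^1$. Taking means at $\Xi=0$ gives the formula for constant $U$.

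Now define $W$ by $\int E^{-1}(V-gWg^{-1})=0$, so that $|W|\lesssim\|V\|_{H^{-1}}$. The variations $\delta\Xi=E^{-1}(V-gWg^{-1})$ and $\delta Y=[W,Y]$ then give $\delta U=\nabla V$.
\end{proof}

\begin{lemma}\label{lem:zn}
There are holomorphic functions $z_n,\psi_n,e_n$ of $v_{\sim n}$ such that
\begin{equation}\label{zn}
dz_n[i\partial_x^4v+\cN(v)]=i(n^4+\psi_n)z_n+e_n .
\end{equation}
The functions $z_n,e_n$ are covariant, and $\psi_n$ is real and invariant. Moreover
\begin{gather*}
|z_n-v_n|\lesssim N^{-2}\|v\|_2^3,\qquad |dz_n[w]-w_n|\lesssim N^{-2}\|v\|_2^2\|w_{\sim n}\|_1,\\
|\psi_n|\lesssim\|v\|_2^2,\qquad |e_n|\lesssim N^{-4}\|v\|_5^5 .
\end{gather*}
\end{lemma}

\begin{proof}
On a small fixed disc, $Y(\lambda)=\cY(U(\lambda))$ is holomorphic and equals $(\lambda,0)+O(\epsilon_0)$. So $\langle Y,Y'\rangle$ has a unique small zero $\lambda_*$, and this zero is simple. By the implicit function theorem there is a unique automorphism $\gamma=\exp\ad(0,\zeta)$, with $\zeta$ small, that maps $Y'(\lambda_*)$ to a multiple of $(1,0)$. By orthogonality,
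\[
\gamma Y(\lambda_*)=(0,y).
\]
The quantities $\lambda_*,\gamma,y$ are bounded holomorphic functions of the curve $Y$. Put $z_n=\sqrt3\,n\,y$.

This function is covariant and bounded by $CN$, its linear part is $v_n$, and $|dz_n[w]|\lesssim\|w_{\sim n}\|_1$. Covariant functions are odd and invariant functions are even. The Schwarz lemma therefore gives the bounds for $z_n$ and $dz_n$, and also $|\lambda_*|\lesssim N^{-2}\|v\|_2^2$.

For any variation $\delta Y$ of the curve,
\begin{equation}\label{vary}
(0,\delta y)=[\delta\gamma\,\gamma^{-1},(0,y)]+\gamma\,\delta Y(\lambda_*)+\delta\lambda_*\,\gamma Y'(\lambda_*).
\end{equation}
Here $\delta\gamma\,\gamma^{-1}$ is identified with an element of $\mathfrak g$. Both it and $\delta\lambda_*$ are bounded by $C(|\delta Y(\lambda_*)|+|\delta Y'(\lambda_*)|)$. The last term in \eqref{vary} has second component zero. By Lemmas \ref{lem:curv} and \ref{lem:floquet},
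\[
\partial_tY=[W,Y]+d\cY[\mathcal F_1]+\lambda^5d\cY[\mathcal F_2],\qquad |W(\lambda)|\lesssim N^2 .
\]

For $\delta Y=[W,Y]$, formula \eqref{vary} gives $\delta y=i\psi_ny$, where $\psi_n$ is the first component of $\delta\gamma\,\gamma^{-1}+\gamma W(\lambda_*)$. This function is real, invariant and $O(N^2)$, and it vanishes at $v=0$. Hence $|\psi_n|\lesssim\|v\|_2^2$. The other two terms contribute to $\partial_tz_n$ a quantity $e_n$ with
\[
|e_n|\lesssim N^{-4}\|v\|_5^5+N|\lambda_*|^4\lesssim N^{-4}\|v\|_5^5 .
\]
Finally, covariance gives $dz_n[i(n^4+4n^3(D-n))v]=in^4z_n$. Adding this identity yields \eqref{zn}.
\end{proof}

For $n\le-N_0$ we define these functions by reflection in $x$. For $|n|<N_0$ we put $z_n=v_n$ and $\psi_n=0$. Let $\cZ$ be the composite map $u\mapsto v\mapsto z$.

\begin{prop}[Normal form]\label{prop:nf}
For large $K_0$ we have
\begin{equation}\label{near}
\|P_N(\cZ u-u)\|_2\lesssim N^{3r-2}\qquad(\|u\|_X<4),
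\end{equation}
and $\cZ$ has a holomorphic inverse on $\{\|z\|_X<2\}$. On this ball, smooth solutions of \eqref{4NLS} satisfy
\begin{equation}\label{zeq}
\dot z_n=i(n^4+\psi_n)z_n+\cR_n(z).
\end{equation}
The following statements hold, with constants that may depend on $K_0$. All the functions in them are holomorphic.
\begin{enumerate}[(i)]
\item For $|n|\ge N_0$ we have $\psi_n=\mu|z_n|^2+G_n+\Theta_n$, with real terms and $|\Theta_n|\lesssim N^{-1/8}$. The function $G_n$ is invariant and depends only on $z_{\sim n}$. It satisfies $|G_n|\lesssim N^{-2}\|z_{\sim n}\|_2^4$ for $\|z_{\sim n}\|_2\ll N$, and $G_{-n}$ is its reflection.
\item Each $\cR_n$ vanishes to order three, and $|\cR_n|\lesssim N^{5r-4}(1+\|z\|_B)^5$.
\item For $|n|\ge N_0$ the lowest order term of $\cR_n$ is a covariant quintic form $\Pi_n$, and
\begin{gather*}
|\cR_n-\Pi_n|\lesssim N^{-0.7}(1+\|z\|_B)^5,\\
|\Pi_n(f_1,\dots,f_5)|\lesssim N^{-\frac12}\sum_{K\gtrsim N}K^{-1}\prod\|f_j\|_{(K)}.
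\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
Let $z^{(3)}$ be the cubic part of $v\mapsto z$, and compare the cubic terms in \eqref{zn}. By invariance, the quadratic part of $\psi_n$ is a combination of the $|v_m|^2$. The resonant monomials show that it equals $\mu|v_n|^2$. The non-resonant coefficients of $z_n^{(3)}$ are $\mu c_*/\Omega$. The resonant ones are $O(N^{-2})$ by Cauchy's estimate. By \eqref{factor} and \eqref{cubic},
\[
\|P_Nz^{(3)}(v)\|_2\lesssim N^{-2}\big(\|v_{\sim N}\|_2+\|v_{\sim-N}\|_2\big)^3 .
\]
The rest of $z_n$ is $O(N^{5r-4})$, hence $O(N^{5r-7/2})$ in $\ell^2$ over a dyadic block. This proves \eqref{near}. In particular $\|\cZ u-u\|_X\lesssim K_0^{-1/2}$, so the inverse exists by contraction.

The function $\tilde G_n(v)=\psi_n-\mu|z_n|^2$ vanishes to order four, so it is $O(N^{-2}\|v_{\sim n}\|_2^4)$. Put $G_n(z)=\tilde G_n(z-z^{(3)}(z))$. On the relevant modes, $v-z+z^{(3)}(z)$ is $O(N^{5r-7/2})$ in $\ell^2$. Thus $|\Theta_n|\lesssim N^{3r-2}N^{5r-7/2}\le N^{-1/8}$. This is (i).

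For $|n|\ge N_0$ we have $\cR_n=e_n+dz_n[R]$. So $\Pi_n=e_n^{(5)}+\sum_K(\cX_{\cP_K})_n$, where $e_n^{(5)}$ is the quintic part of $e_n$. The bound for $\Pi_n$ follows from \eqref{PK} and from Lemma \ref{lem:zn} by polarization. We estimate $\cR_n-\Pi_n$, omitting the factor $(1+\|z\|_B)^5$. The Schwarz lemma and \eqref{R1} give
\[
|e_n-e_n^{(5)}|\lesssim N^{2r-2}N^{5r-4},\qquad |dz_n[R]-R_n|\lesssim N^{2r-2}N^{5r-\frac{41}{12}}\le N^{-0.72}.
\]
Next we use \eqref{R2}. Finally $\|z-v\|_{(K)}\lesssim1$, so replacing $v$ by $z$ in $\Pi_n$ costs \eqref{replace}. This proves (iii).

Since $-0.7\le5r-4$, (iii) implies (ii) for $|n|\ge N_0$. For the finitely many other $n$ we have $\cR_n=\cN(v)_n+R_n$, and (ii) follows from \eqref{R1}.
\end{proof}

\section{Proof of Theorem \ref{thm:wp}}\label{sec:wp}

Choose $\rho,r$ as in \eqref{exps}. We begin with the estimate for differences.

\begin{prop}\label{prop:unique}
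Let $z,z'\in C([0,T];H^s)\cap L^6([0,T];B)$ solve \eqref{zeq}, with $X$ norms at most $1$. If $z(0)=z'(0)$, then $z=z'$.
\end{prop}

\begin{proof}
Suppose $z(t_0)=z'(t_0)$. It suffices to prove equality on $J=[t_0,t_0+\tau]$ for some $\tau>0$. Write $\Delta$ for the difference of a quantity between the two solutions, and put
\[
\mathcal D=\|\Delta z\|_{L^\infty(J;X)}+\|\Delta z\|_{L^6(J;B)}.
\]
By Proposition \ref{prop:nf}(ii) and \eqref{cauchy},
\begin{equation}\label{DR}
|\cR_n|\lesssim N^{5r-4}f(t),\qquad |\Delta\cR_n|\lesssim N^{5r-4}f(t)\|\Delta z\|_B,
\end{equation}
where $f=(1+\|z\|_B+\|z'\|_B)^5\in L_t^{6/5}$.

\textbf{Actions.} Let $I_n=|z_n|^2$. Since $\psi_n$ is real, $\dot I_n=2\operatorname{Re}(\bar z_n\cR_n)$. By \eqref{DR} and the Cauchy--Schwarz inequality, on $J$ we have
\begin{equation}\label{DI}
|\Delta I_n|\lesssim N^{6r-4}\mathcal D\le\mathcal D,\qquad \sum_{|m|\approx N}|\Delta I_m|\lesssim N^{6r-\frac72}\mathcal D .
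\end{equation}

\textbf{Phases.} Let $\Psi_n(t)=\int_{t_0}^t(n^4+\psi_n)$. We claim that
\begin{equation}\label{DPsi}
|\Delta\Psi_n|\lesssim\mathcal D .
\end{equation}
The term $\mu I_n$ is covered by \eqref{DI}, and $\Theta_n$ by Cauchy's estimate. Split
\[
G_n=G^{\rm res}+G^{\rm nr}+G^{\ge6}
\]
into its resonant quartic part, its non-resonant quartic part, and the rest. We have $|G^{\ge6}|\lesssim N^{6r-4}\le1$, so Cauchy's estimate applies to it as well. The quartic coefficients are $O(N^{-2})$, and $G^{\rm res}$ is a quadratic form in the $I_m$. By \eqref{DI},
\[
|\Delta G^{\rm res}|\lesssim N^{2r-2}N^{6r-\frac72}\mathcal D\le\mathcal D .
\]

Divide each coefficient of $G^{\rm nr}$ by $i\Omega$, and call the resulting form $E$. By \eqref{factor} and \eqref{cubic}, $|E|\lesssim N^{-4}\|z_{\sim n}\|_2^4$. Moreover
\[
G^{\rm nr}=\frac d{dt}E-dE\big[(i\psi_mz_m+\cR_m)_m\big].
\]
Since $|\psi_m|\lesssim N^{2r}$ here, the last term is a holomorphic function bounded by $CN^{6r-4}(1+\|z\|_B)^5$. Now \eqref{cauchy} completes the proof of \eqref{DPsi}.

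\textbf{Conclusion.} We have
\begin{equation}\label{duh}
z_n(t)=e^{i\Psi_n(t)}z_n(t_0)+\int_{t_0}^te^{i\Psi_n(t)-i\Psi_n(t')}\cR_n\,dt' .
\end{equation}
By \eqref{DR} and \eqref{DPsi}, the difference of the integral terms is $O(N^{5r-4}\mathcal D)$. This is square summable in $n$, and $L^2\subset B\subset X$. The difference $y_n$ of the first terms satisfies
\[
|y_n|+N^{-2}|\dot y_n-in^4y_n|\lesssim\mathcal D|z_n(t_0)| .
\]
Lemma \ref{lem:str}, applied on intervals of length at most $N^{-2}$, gives
\[
\|P_Ny\|_{L^\infty(J;L^2)}+\|P_Ny\|_{L^6(J\times\T)}\lesssim N^{\epsilon-s}\mathcal D .
\]
The same bound holds if $y$ is restricted to any set of modes. Since $-s<r$, there is $N_1$, independent of $\tau\le1$, such that the modes $|n|>N_1$ contribute at most $\mathcal D/2$ to $\mathcal D$. For $|n|\le N_1$, \eqref{zeq} and \eqref{DR} give
\[
|\Delta z_n|\le C(N_1)\big(\tau+\|f\|_{L^{6/5}(J)}\big)\mathcal D .
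\]
Hence $\mathcal D=0$ for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
By time reversal it is enough to consider $[0,T]$. Let smooth data $u_0^k$ converge in $H^s$, and fix $K_0$ as in Proposition \ref{prop:apriori}. Since $r<\frac23$, \eqref{near} shows that $\cZ^{\pm1}-\mathrm{Id}$ are bounded and continuous from $X$ to $L^2$. The functions $z^k=\cZ u^k$ therefore satisfy
\[
\|z^k\|_{L^\infty X}\le1,\qquad \|P_Nz^k\|_{L^6_{t,x}}\lesssim N^{\frac{\rho+r}2}.
\]
In particular they are bounded in $L^6_tB$. By \eqref{duh},
\[
|z_n^k(t)|\le|z_n^k(0)|+CN^{5r-4},
\]
so their $H^s$ tails are uniformly small. Each $\dot z_n^k$ is bounded in $L_t^{6/5}$. By the Arzel\`a--Ascoli theorem, $(z^k)$ is precompact in $C([0,T];H^s)$.

A convergent subsequence also converges in $L^6_tB$, by the dyadic $L^6$ bounds. Its limit thus solves \eqref{zeq}. By Proposition \ref{prop:unique} the whole sequence converges, and so does $u^k=\cZ^{-1}z^k$. The solution map therefore takes every sequence of smooth data that converges in $H^s$ to a convergent sequence. Hence it has a unique continuous extension.
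\end{proof}

\section{Proof of Theorem \ref{thm:ip}}\label{sec:ip}

Take $r=0.67$ and fix $K_0$ as in Proposition \ref{prop:nf}. Let $j_0$ be large, and for $j\ge j_0$ put
\[
n_j=2^{j^2},\qquad m_j=n_j+n_{j+1},\qquad T_j=\{n_j,n_{j+1},-m_j\}.
\]
Each $T_j$ has sum zero. Hence $\cM_j=\prod_{a\in T_j}z_a\bar z_{-a}$ is an invariant monomial that commutes with $H_0$. The next lemma says that these resonances are active. This is where the non-integrability of \eqref{4NLS} enters.

\begin{lemma}\label{lem:coef}
Let $|n|\ge N_0$. In $2\operatorname{Re}(\bar z_n\Pi_n)$, every monomial $|z_az_bz_c|^2$ has coefficient zero. If $\pm n\in T_j$, the monomials $\cM_j$ and $\overline{\cM_j}$ contribute $\pm2h_j\operatorname{Im}\cM_j$, where
\[
h_j=\sum_{\{a,b\}\subset T_j}\frac3{(a^2+b^2)(2a^2+3ab+2b^2)}\approx n_{j+1}^{-4}.
\]
\end{lemma}

\begin{proof}
Expand $|z_n|^2=|u_n|^2+I^{(4)}+I^{(6)}+\cdots$ in powers of $u$. By \eqref{zeq},
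\[
\{I^{(4)},H_0\}+\{|u_n|^2,Q\}=0,\qquad \{I^{(6)},H_0\}+\{I^{(4)},Q\}=2\operatorname{Re}(\bar u_n\Pi_n(u)).
\]
The monomials in question commute with $H_0$, so they do not occur in $\{I^{(6)},H_0\}$.

Let $k_n(\mathfrak a)$ be the exponent of $u_n$ minus that of $\bar u_n$ in a monomial $\mathfrak a$. By the first identity, the coefficient of a non-resonant $\mathfrak a$ in $I^{(4)}$ is $k_n(\mathfrak a)/\Omega(\mathfrak a)$ times its coefficient in $Q$. The rest of $I^{(4)}$ is a real polynomial in the $|u_m|^2$. So $\{I^{(4)},Q\}$ has imaginary coefficients. As it is real valued, the first claim follows.

Write $T_j=\{a,b,c\}$. The monomial $\cM_j$ has six distinct modes, so it arises only from pairs of non-resonant monomials
\[
\mathfrak a=u_au_b\bar u_d\bar u_e,\qquad \mathfrak b=u_eu_c\bar u_{d'}\bar u_{d''},
\]
where $\{d,d',d''\}=-T_j$ and $e=a+b-d$. There are nine such pairs. Both monomials have coefficient $-2\mu$ in $Q$. Also $\{\mathfrak a,\mathfrak b\}=-i\cM_j$ and $\Omega(\mathfrak b)=-\Omega(\mathfrak a)$. The coefficient of $\cM_j$ is therefore
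\[
-4ik_n(\cM_j)\sum\Omega(\mathfrak a)^{-1}.
\]
For $d=-c,-a,-b$ the values of $\Omega(\mathfrak a)$ are
\[
-ab(4a^2+6ab+4b^2),\qquad 8ac(a^2+c^2),\qquad 8bc(b^2+c^2).
\]
Consequently
\[
4\sum\frac1{\Omega(\mathfrak a)}=\sum_{\{a,b\}\subset T_j}\Big(\frac1{ab(a^2+b^2)}-\frac2{ab(2a^2+3ab+2b^2)}\Big)=h_j,
\]
which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ip}]
Constants below do not depend on $j_0$, $J$ or $\varepsilon$, and $0\le t\le1$.

\textbf{Step 1. The data.} Define $\zeta$, supported on the modes $\pm n_j,\pm m_j$, by
\[
|\zeta_{\pm n_j}|^2=2^{10j}n_j^{4/3},\qquad |\zeta_{\pm m_j}|=|\zeta_{n_{j+1}}| .
\]
We let $\zeta_{m_j}$ have the sign of $-\mu$ and take the other coefficients positive. Then $|\zeta_n|=N^{2/3+o(1)}$ on the support. Thus $\zeta\in H^s$ for all $s<-\frac23$, and each of these norms tends to $0$ as $j_0\to\infty$. Let $u_0=\cZ^{-1}\zeta$. By \eqref{near}, $\cZ^{-1}-\mathrm{Id}$ is Lipschitz from the unit ball of $X$ to $H^{-1/20}$. So $u_0$ has the required regularity and size.

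Let $\theta=-(3+\sqrt5)/2$, so that $\theta+3+\theta^{-1}=0$, and put
\[
p_j^*=\varepsilon\big(\theta^{j-j_0+1}-\theta^{-(j-j_0+1)}\big).
\]
For $J>j_0$ let $\cS=\bigcup_{j\le J}(T_j\cup-T_j)$. Let $z(0)$ be the restriction of $\zeta$ to $\cS$, except that the positive coefficient $z_{-m_J}(0)$ is given by
\[
|z_{-m_J}(0)|^2=|\zeta_{-m_J}|^2+\mu p_{J+1}^* .
\]
For every $\varepsilon$, these data converge to $\zeta$ in $H^s$, $s<-\frac23$, as $J\to\infty$.

We have $\cZ^{-1}z(0)\in H^{-1/20}$. By Theorem \ref{thm:wp} it generates a solution $u^{J,\varepsilon}$, which is a limit of smooth solutions in $C([0,1];H^{-1/20})$. Since $H^{-1/20}\subset B$, the function $z=\cZ u^{J,\varepsilon}$ solves \eqref{zeq} as long as it stays small in $B$. By \eqref{duh} and Proposition \ref{prop:nf}(ii),
\[
z_n(t)=e^{i\Psi_n}z_n(0)+O\big(N^{-0.65}\sup\nolimits_{[0,t]}\|z\|_B^3\big).
\]
The sum $\sum N^{-r}|z_n(0)|$ is small, so a continuity argument shows that $\|z\|_B$ stays small on $[0,1]$. Hence
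\begin{equation}\label{amp}
\big||z_n(t)|-|z_n(0)|\big|\lesssim N^{-0.65}.
\end{equation}
In particular, the part $w$ of $z$ outside $\cS$ satisfies $\|P_Nw\|_2\lesssim N^{-0.15}$ and $\|w\|_{(K)}\lesssim1$.

\textbf{Step 2. The phases.} Let $n\in\cS$. At most two elements of $\cS$ are comparable to $n$ and have its sign. An invariant function of two modes depends only on their moduli. The gradient of $G_n$ is $O(N^{3r-2})=O(N^{0.01})$ in $\ell^2$. By Step 1, $G_n(z(t))=G_n(\zeta)+O(N^{-1/8})$. Also $|\cR_n/z_n|\lesssim N^{-1}$. Therefore
\begin{equation}\label{phase}
\dot z_n=i\big(\nu_n+\mu(|z_n|^2-|\zeta_n|^2)+O(N^{-1/8})\big)z_n,
\end{equation}
where $\nu_n=n^4+\mu|\zeta_n|^2+G_n(\zeta)$. We have $\nu_n=n^4+O(N^2)$, and $\nu_{-n}=\nu_n$ by reflection. By \eqref{amp}, the bracket in \eqref{phase} equals $\nu_n+O(N^{0.02})$.

\textbf{Step 3. The actions.} Let $n\in\cS$. We compute
\[
|z_n(t)|^2-|z_n(0)|^2=\int_0^t2\operatorname{Re}(\bar z_n\cR_n)
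\]
up to $O(N^{-1/40})$. By Proposition \ref{prop:nf}(iii) we may replace $\cR_n$ by $\Pi_n$. Note that $\|z\|_{(K)}\le K^{1/6+o(1)}$. The bound for $\Pi_n$ shows that the terms of $\Pi_n$ that contain $w$, or a mode $|m|<N^{1/2}$, or a mode $|m|>N^2$, add up to $O(N^{-3/4+o(1)})$. They may be dropped.

There remain $N^{o(1)}$ sextic monomials $\mathfrak a$ in the modes of $\cS$. Together with its coefficient, each has size at most $N^{o(1)}$. By \eqref{phase},
\[
\dot{\mathfrak a}=\big(i\nu+O(N^{0.04})\big)\mathfrak a,\qquad \nu=\sum_{m>0}(k_m+k_{-m})\nu_m,\qquad k_m=k_m(\mathfrak a).
\]
Suppose that some $k_m+k_{-m}\ne0$, and take the highest pair $\{n_{j+1},m_j\}$ in which this happens. That pair contributes at least $cn_{j+1}^3n_j$ to $|\nu|$, and the lower modes contribute $O(n_j^4)$. If it happens only for $m=n_{j_0}$, then $|\nu|\gtrsim n_{j_0}^4$. In both cases $|\nu|\gtrsim N^{3/2}$, so the time integral of this term is $O(N^{-1})$.

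Otherwise $k_{-m}=-k_m$ for all $m$. Then $\sum_{m>0}|k_m|\le3$, and translation invariance gives $\sum_{m>0}k_mm=0$. The only solutions of $a=b+c$ in positive elements of $\cS$ are $m_j=n_j+n_{j+1}$. So $\mathfrak a$ is a product of actions or one of the $\cM_j,\overline{\cM_j}$. Lemma \ref{lem:coef} gives
\begin{equation}\label{act}
|z_n(t)|^2-|z_n(0)|^2=\sum_{j\le J}2k_n(\cM_j)h_j\int_0^t\operatorname{Im}\cM_j+O(N^{-1/40}).
\end{equation}

\textbf{Step 4. The chain of pendula.} For $j_0\le j\le J$ write $\cM_j=-\mu|\cM_j|e^{i\phi_j}$, with $\phi_j$ continuous and $\phi_j(0)=0$. Put $\Lambda_j^2=4h_j|\cM_j(\zeta)|$. Then $\Lambda_j^2\approx2^{(30-8/3)j}$, so $100^j\le\Lambda_j\le2^{15j}$. Define $p_j$ by
\[
\dot p_j=-\Lambda_j^2\sin\phi_j,\qquad p_j(0)=0,
\]
and set $p_{j_0-1}=p_{J+1}=0$. By \eqref{amp}, $|\cM_j|=|\cM_j(\zeta)|(1+O(n_j^{-1}))$. So \eqref{act} becomes
\begin{equation}\label{act2}
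|z_n(t)|^2-|z_n(0)|^2=\frac\mu2\sum_jk_n(\cM_j)p_j+O(N^{-1/40}).
\end{equation}
Insert this into \eqref{phase}. The $\nu_n$ cancel in $\dot\phi_j$, and consecutive triples share one mode. We obtain
\[
\dot\phi_j=3p_j+p_{j-1}+p_{j+1}+1_{j=J}\,p_{J+1}^*+f_j,\qquad |f_j|\lesssim n_j^{-1/40}.
\]

Let $A$ be the tridiagonal matrix with entries $1,3,1$, so that $1\le A\le5$. Let $\Lambda=\operatorname{diag}(\Lambda_j)$ and $\tilde p=(p_j-p_j^*)_{j_0\le j\le J}$. By the choice of $p^*$,
\begin{equation}\label{chain}
\dot{\tilde p}=-\Lambda^2\phi+\Lambda^2(\phi-\sin\phi),\qquad \dot\phi=A\tilde p+f .
\end{equation}
The linear part of this system conserves both
\[
\tilde p\cdot A\tilde p+|\Lambda\phi|^2\qquad\text{and}\qquad|\Lambda^{-1}\tilde p|^2+\phi\cdot A^{-1}\phi .
\]
By interpolation, its flow is uniformly bounded in the norm $\mathcal A=|\Lambda^{-1/2}\tilde p|+|\Lambda^{1/2}\phi|$. Since $|\Lambda^{3/2}(\phi-\sin\phi)|\le|\Lambda^{1/2}\phi|^3$, Duhamel's formula gives
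\[
\mathcal A(t)\lesssim|\Lambda^{-1/2}p^*|+\sup|\Lambda^{1/2}f|+\int_0^t\mathcal A^3 .
\]
The first two terms tend to zero as $j_0\to\infty$, uniformly in $J$ and $\varepsilon$. Thus $\mathcal A\le1$ on $[0,1]$.

The second equation in \eqref{chain} now gives $\int_0^t\tilde p=A^{-1}(\phi(t)-\int_0^tf)=O(1)$. By \eqref{act2}, for $j_0\le j<J$,
\begin{equation}\label{final}
\int_0^t\big(|z_{-m_j}|^2-|\zeta_{-m_j}|^2\big)dt'=\frac\mu2\,t\,p_j^*+O(1).
\end{equation}

\textbf{Step 5. The limit.} Fix $\varepsilon$. By \eqref{amp} and \eqref{zeq}, the functions $z$, indexed by $J$, have uniformly small tails and equicontinuous modes. A subsequence therefore converges in $C([0,1];H^s)$ for every $s<-\frac23$, and hence also in $C([0,1];X)$. Call the limit $z^\varepsilon$ and put $u^\varepsilon=\cZ^{-1}z^\varepsilon$. Then $u^\varepsilon(0)=u_0$ and $u^{J,\varepsilon}\to u^\varepsilon$ along the subsequence. Each $u^{J,\varepsilon}$ is within $1/J$ of a smooth solution in $C([0,1];H^{-1/20})$. This proves (i).

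The limit $z^\varepsilon$ satisfies \eqref{final} for every $j\ge j_0$. If $u^\varepsilon=u^{\varepsilon'}$ on $[0,T]$, it follows that $T|\varepsilon-\varepsilon'||\theta|^{j-j_0}$ is bounded in $j$. Hence $\varepsilon=\varepsilon'$, which proves (ii).
\end{proof}

\end{document}
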